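\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\lsm}{\lesssim}
\newcommand{\dt}{\partial_\tau}
\newcommand{\ds}{\partial_s}

\begin{document}

\title[On $L^p$-improving for averages over real-analytic hypersurfaces]{On $L^p$-improving for averages associated to real-analytic hypersurfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all pairs $(p,q)$, endpoints included, for which the local averaging operator over an arbitrary real-analytic hypersurface in $\R^3$ maps $L^p$ to $L^q$. The points $(1/p,1/q)$ form a closed polygon. It is described by a covering condition involving parallelepipeds, and also by finitely many inequalities read off from a resolution of singularities.
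\end{abstract}

\maketitle

\section{Introduction}

We study the $L^p\to L^q$ mapping properties of convolution with surface measure on a real-analytic hypersurface in $\R^3$. No assumption of homogeneity, convexity or curvature is made.

For nonvanishing Gaussian curvature the answer is due to Littman \cite{L}. Homogeneous polynomials and sums of powers were treated by Ferreyra, Godoy and Urciuolo \cite{FGU98,FGU06,U}, and convex hypersurfaces by Iosevich, Sawyer and Seeger \cite{ISS}. Dendrinos and Zimmermann \cite{DZ} considered mixed homogeneous polynomials, as a step towards real-analytic functions, and obtained ranges that are in many cases sharp up to the boundary. Schwend \cite{S} then found the exact range of restricted weak type for that class, leaving open the strong type at the vertices. For real-analytic functions, Greenblatt \cite{Gb} obtained open ranges which are sharp up to the boundary under generic conditions. We give the exact strong type range for every real-analytic function. For mixed homogeneous polynomials this supplies the missing endpoint estimates.

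A related line of work concerns weights and testing conditions. Oberlin \cite{O00} and Gressman \cite{G13} proved $L^{4/3}\to L^4$ estimates for affine surface measure. For polynomial graphs, Gressman's testing theorem \cite{G22} characterises boundedness on the line $q=3p$ and on its dual. Our criterion applies to all exponents.

\section{Statements of results}

Let $\varphi$ be real-analytic near $0\in\R^2$. After an affine change of variables we have $\varphi(0)=0$ and $\nabla\varphi(0)=0$. Put $\Phi(y)=(y,\varphi(y))$ and
\[
\A_Uf(x)=\int_Uf(x-\Phi(y))\,dy .
\]
Only exponents $1\le p\le q\le\infty$ need to be considered, and we describe them by
\[
\alpha=\frac1p-\frac1q,\qquad \sigma=\min\Big\{\frac1p,\ 1-\frac1q\Big\}.
\]
Two pairs have the same $(\alpha,\sigma)$ exactly when they are equal or dual. We write $f\lsm g$ if $|f|\le C|g|$, and $f\sim g$ if $f\lsm g\lsm f$.

The graph is a \emph{cylinder} if $\varphi$ is constant in some direction. For all other graphs we use the following coordinates. A \emph{unit} is a convergent power series in $t=(t_1,t_2)$ with nonzero constant term. A \emph{near-monomial} with exponent $A\in\N_0^2$ is $t^A$ times a unit. Consider an analytic germ $\pi\colon(\R^2,0)\to(\R^2,0)$, injective on $(0,r)^2$ for small $r$, together with a system of linear coordinates on $\R^3$. We write $\Phi=(\Phi_1,\Phi_2,\Phi_3)$ also for $\Phi\circ\pi$ in these coordinates, and set $N=t_1\partial_1\Phi\times t_2\partial_2\Phi$. These data form a \emph{chart} if:
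\begin{itemize}
\item[(i)] $\det\pi'$, the $\Phi_i$ and the $N_i$ are near-monomials, and $\det\varphi''\circ\pi$ is a near-monomial or zero;
\item[(ii)] the $\Phi_i$ have distinct exponents $A_i$, the $N_i$ have distinct exponents, and one of the $N_i$ divides the others;
\item[(iii)] $N_1\Phi_1$ and $N_2\Phi_2$ have the same exponent and divide $N_3\Phi_3$, and $\Phi_1$ is a constant multiple of $t^{A_1}$.
\end{itemize}

\begin{proposition}\label{charts}
Suppose the graph is not a cylinder, and assign a small number $r>0$ to each chart. Then finitely many of the sets $\pi((0,r)^2)$ cover a neighbourhood of the origin up to a null set.
\end{proposition}

To a chart we attach the functions
\begin{gather*}
m=|t_1t_2\det\pi'|,\qquad V=|\Phi_1\Phi_2\Phi_3|,\qquad \Lambda=|N_1\Phi_1|,\qquad D=|N_1N_2N_3|,\\
W=m^4|\det\varphi''\circ\pi|,\qquad \beta=\frac\Lambda V,\qquad\delta=\frac D{\Lambda^2},\qquad \eta=\frac WD,\qquad \Delta=\frac{\Lambda^3}D,\\
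\Theta=\Lambda^{-1}|N\cdot(t_1\partial_1+t_2\partial_2)^2\Phi|+\delta^{1/2}+\eta^{1/2}.
\end{gather*}
All but $\Theta$ are comparable to monomials or vanish. We shall see that $\Theta^2$ is comparable to a sum of at most three monomials.

\begin{theorem}\label{main}
There is a neighbourhood $U_0$ of the origin such that, for every neighbourhood $U\subseteq U_0$ of the origin and all $1\le p\le q\le\infty$, the following are equivalent.
\begin{itemize}
\item[(a)] $\A_U$ is bounded from $L^p(\R^3)$ to $L^q(\R^3)$.
\item[(b)] $\A_U$ is of restricted weak type $(p,q)$.
\item[(c)] There is a constant $C$ such that
\begin{equation}\label{cover}
|\Omega|\le C|K|^\alpha n^\sigma
\end{equation}
whenever $\Omega\subseteq U$ is measurable and $\Phi(\Omega)$ is covered by $n$ translates of a parallelepiped $K$.
\end{itemize}
If the graph is not a cylinder, they are also equivalent to:
\begin{itemize}
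\item[(d)] $3\alpha\le2\sigma$, and in every chart the functions
\begin{gather*}
B_1=mV^{-\alpha},\qquad B_2=B_1(\beta\Theta)^{\frac13-2\alpha},\qquad B_3=B_1\beta^{\sigma-3\alpha}\Theta^{1-2\sigma},\\
B_4=m\Delta^{-\alpha}\delta^{\sigma-3\alpha},\qquad B_5=B_4\,\eta^{\frac{1-3\alpha}2}\Theta^{3\alpha-2\sigma}
\end{gather*}
are bounded on $(0,r)^2$ for small $r$. If $\det\varphi''$ vanishes identically, the condition on $B_5$ means $\alpha\le1/3$.
\end{itemize}
It suffices to check \textup{(d)} in a finite family of charts depending only on $\varphi$. In all cases the admissible points $(1/p,1/q)$ form a closed convex polygon, possibly a segment, which has rational vertices and does not depend on $U$.
\end{theorem}

By positivity, $\mathbf 1_U$ may be replaced by any bounded nonnegative cutoff supported in $U_0$ and bounded below near the origin. By compactness, (a), (b) and (c) are also equivalent for surface measure on any compact real-analytic surface.

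Now let $\varphi$ be a mixed homogeneous polynomial as in the main theorem of \cite{DZ}, so that it is neither homogeneous nor a monomial. Let $d$ be its Newton distance. Let $d_R$ be the larger of the Newton distances of $\varphi-\varphi(0,y_2)$ and $\varphi-\varphi(y_1,0)$. Let $h(\varphi)$ be the maximum of $d$ and the multiplicities of the real factors of $\varphi$ that are irreducible over $\mathbb C$. Schwend \cite{S} proved that $\A_{[-1,1]^2}$ is of restricted weak type $(p,q)$ if and only if
\begin{equation}\label{schwend}
0\le\alpha\le\min\Big\{\frac{2\sigma}3,\ \frac1{d+1},\ \frac1{h(\varphi)},\ \frac{1+\sigma}{h(\varphi)+2},\ \frac{1+d_R\sigma}{2d_R+1}\Big\}.
\end{equation}
The dilations of $\varphi$ move $[-1,1]^2$ into $U_0$, so Theorem \ref{main} gives the following.

\begin{corollary}\label{mixed}
For such $\varphi$, the operator $\A_{[-1,1]^2}$ is bounded from $L^p(\R^3)$ to $L^q(\R^3)$ if and only if \eqref{schwend} holds.
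\end{corollary}

To illustrate (d), take $\varphi=(y_2-y_1^2)^k$, $k\ge2$, and $\pi(t)=(t_1,t_1^2(1+t_2))$. Then $m=t_1^3t_2$, $V\sim\Lambda\sim t_1^{2k+3}t_2^k$, $\delta\sim t_2$ and $\eta\sim\Theta\sim1$. This chart yields the conditions $k\alpha\le1$, $(2k+3)\alpha\le3$ and $(k+2)\alpha\le1+\sigma$.

The general range is not that of the mixed homogeneous principal part. For $\varphi=y_1^2/(1-y_2)+y_2^k$ the gradient maps each line $y_2=\mathrm{const}$ to a parabola, so Proposition \ref{gauss} below, with $\gamma=1/3$, gives boundedness from $L^{6/5}$ to $L^2$. By \eqref{schwend} this fails for $y_1^2+y_2^k$ when $k\ge5$. Our proof uses analyticity, and we make no claim for merely smooth hypersurfaces.

Section \ref{geom} sorts the charts into four cases and divides them into small squares. Section \ref{nec} proves (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d). Sections \ref{prelim}--\ref{parallel} prove (d)$\Rightarrow$(a). On each square we interpolate between four estimates, with bounds that match the $B_i$. The squares must then be summed without loss. For this we use the language of entropy, in which we recast Christ's method of refinements \cite{C98,C11} and an orthogonality argument in the spirit of \cite{CDSS,S}. We also use the Littlewood--Paley argument of Christ \cite{C88} (see also \cite{FGU98}). Section \ref{cyl} treats cylinders, and Section \ref{last} contains two postponed proofs.

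We shall use Gabrielov's theorem in the following form (see \cite[Theorem 3.14]{BM}). If a map is analytic near a compact set, then the number of isolated points of a fibre in that set is uniformly bounded.

\section{The geometry of a chart}\label{geom}

Fix a chart and a small $r$. We use the coordinates
\[
\tau=\log t^{A_1},\qquad s=\log(t_1/t_2).
\]
Then $\dt=(t_1\partial_1+t_2\partial_2)/|A_1|$, where $|A|$ is the sum of the entries of $A$. Also $\ds$ multiplies $t^A$ by a number which vanishes exactly when $A$ is a multiple of $A_1$. Up to a factor $1+o(1)$ as $r\to0$, with all derivatives, a near-monomial is a constant times the exponential of a linear function of $(\tau,s)$. We replace $N$ by its constant multiple $\dt\Phi\times\ds\Phi$. We write $f\equiv g$ if $f/g$ is comparable to a function of $\tau$ alone.

Put $\lambda_i=|A_i|/|A_1|>0$, and let $\nu_i$ be the value of $N_i\Phi_i/(N_1\Phi_1)$ at $t=0$. Since $N\cdot t_k\partial_k\Phi=0$,
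\begin{equation}\label{rel}
\nu_1A_1+\nu_2A_2+\nu_3A_3=0,\qquad \nu_1\nu_2\ne0 .
\end{equation}
In the original coordinates $N$ is a constant multiple of $m(-\nabla\varphi,1)$. Hence $m\sim\max|N_i|$, and $W$ is a constant multiple of each of
\begin{equation}\label{W}
|\det(N,\dt N,\ds N)|,\qquad |(N\cdot\dt^2\Phi)(N\cdot\ds^2\Phi)-(N\cdot\dt\ds\Phi)^2| .
\end{equation}
Let $u=N_1/N_2$ and $v=N_3/N_2$. By the first expression, $\eta$ is a constant multiple of the absolute Jacobian of $(\log|u|,\log|v|)$ with respect to $(\tau,s)$. Thus $\eta\lsm1$, and $\eta\sim1$ exactly when the exponents of $u$ and $v$ are linearly independent.

\medskip
\noindent\textit{Case 0: $A_1$ and $A_2$ are linearly independent.} We claim that
\begin{equation}\label{case0}
\Lambda\sim\Delta\sim V,\qquad D\sim V^2,\qquad\beta\sim\delta\sim\eta\sim\Theta\sim1 .
\end{equation}
By \eqref{rel} the $A_i$ are pairwise independent, so $N_i\sim V/\Phi_i$. It remains to show that $\eta\sim1$, that is, that the points $A_i$ are not collinear. Two of the linear coordinates are local coordinates on the surface, so after relabelling $\Phi_3$ is a convergent power series in $\Phi_1,\Phi_2$. Comparing orders along $t=(\rho,\rho^{\sqrt2})$ gives $A_3=aA_1+bA_2$ with $a,b\in\N_0$. Pairwise independence forces $a,b\ge1$. Hence $a+b\ne1$, as required.

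\medskip
Suppose now that $A_2=\lambda_2A_1$. Then $\lambda_2\neq\lambda_1=1$, and $u\sim\Phi_2/\Phi_1\equiv1$. Since $\dt\Phi_1=\Phi_1$ and $\ds\Phi_1=0$,
\begin{equation}\label{ds}
\ds\Phi=\Phi_1^{-1}(0,N_3,-N_2),\qquad \ds\Phi_2\sim\delta\Phi_2,\qquad\ds\Phi_3\sim\beta\Phi_3,\qquad\delta\lsm\beta\lsm1 .
\end{equation}
The $s$-derivative of a power series contains no monomial whose exponent is a multiple of $A_1$. Therefore
\begin{equation}\label{nonconst}
N_i\not\equiv1,\qquad m\not\equiv1,\qquad\Lambda\not\equiv1,\qquad\delta\not\equiv1,
\end{equation}
and $\delta\to0$ as $t\to0$. Moreover,
\begin{equation}\label{rank1}
\text{if }\eta\not\sim1,\text{ then } N_1\equiv N_2\equiv N_3\equiv m\equiv\Lambda\equiv\delta\text{ and }D\equiv\delta^3 .
\end{equation}
The operator $\mathcal L=\dt^2-\dt$ annihilates $\Phi_1$, and $\mathcal L\Phi_2$ is a unit times $\Phi_2$. Define the analytic function
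\[
\theta=\frac{N\cdot\dt^2\Phi}{N_2\mathcal L\Phi_2}=1+v\,\frac{\mathcal L\Phi_3}{\mathcal L\Phi_2}.
\]
Then $N\cdot\dt^2\Phi\sim\Lambda\theta$, and $\theta(0)$ is a nonzero multiple of $\sum\nu_i\lambda_i^2$. By \eqref{rel}, $\theta(0)\ne0$ if $\nu_3=0$. This leaves three cases.

\medskip
\noindent\textit{Case I: $A_3$ is not a multiple of $A_1$.} Here $\nu_3=0$, $\beta\sim1$ and $\theta\sim\Theta\sim1$.

\noindent\textit{Case II: $A_3=\lambda_3A_1$ and $\theta(0)\ne0$.} Here $V\equiv1$ and $\theta\sim\Theta\sim1$.

\noindent\textit{Case III: $A_3=\lambda_3A_1$ and $\theta(0)=0$.} Here $V\equiv1$ and $\nu_3\ne0$. Hence $\beta\sim\delta$, $\Delta\sim V$ and $\eta\not\sim1$.

\medskip
The next lemma is proved in Section \ref{last}.

\begin{lemma}\label{theta}
In Case III there is a monomial $G\equiv1$, or else $G=0$, such that $\Theta^2\sim G+\eta+\delta$. We have $\ds\log|v|=O(\Theta)$, and $\theta\sim\Theta$ wherever $\Theta^2/\delta$ is sufficiently large.
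\end{lemma}

It follows that each $\log B_i$ is, up to a bounded error, a piecewise linear function of $(\log t_1,\log t_2)$, on a rational fan that does not depend on $(\alpha,\sigma)$. It is bounded above exactly when it is nonpositive on the rays of the fan. So in one chart, (d) is a finite system of non-strict linear inequalities in $(\alpha,\sigma)$, with rational coefficients and independent of $r$. By Proposition \ref{charts}, the last paragraph of Theorem \ref{main} follows once we show that (c) implies (d), and that (d) in one chart implies the boundedness of $\A_{\pi((0,r)^2)}$.

Fix a small $r_0>0$. Let $Q_{jk}$ be the square in the $(\tau,s)$-plane with centre $(jr_0,kr_0)$ and side $2r_0$; we keep those squares that meet the region $t\in(0,r)^2$. Near each square, $m,V,\dots,\Theta$ are comparable to their values at the centre, and we treat them as constants there. In particular $dy\sim m\,d\tau ds$. In Cases I--III we fix a large constant $M$, and call a square \emph{regular} if $\Theta^2\ge M\delta$ at its centre. Near a regular square we have $\theta\sim\Theta$. In Cases I and II all squares are regular, since $r$ is small.

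\section{Necessary conditions}\label{nec}

Clearly (a) implies (b).

\begin{lemma}
\textup{(b)} implies \textup{(c)}, and \textup{(c)} implies $3\alpha\le2\sigma$.
\end{lemma}
\begin{proof}
Let $K$ be centred at the origin, let $\Phi(\Omega)\subseteq\bigcup_{i=1}^n(x_i+K)$, and put $F=\bigcup_i(x_i+2K)$. Then
\[
|\Omega||K|\le\langle\A_U\mathbf 1_K,\mathbf 1_F\rangle\lsm|K|^{1/p}(n|K|)^{1/q'} .
\]
The adjoint of $\A_U$ is conjugate to $\A_U$ by a reflection, so $n^{1/q'}$ may also be replaced by $n^{1/p}$. This proves \eqref{cover}. Small cubes $K$, with $\Omega=U$, give $3\alpha\le2\sigma$.
\end{proof}

Assume (c), and fix a square $Q$ so close to $t=0$ that $\pi(Q)\subseteq U$. In Case 0 every $B_i$ is comparable to $B_1$, and $B_1\lsm1$ because $\Phi(Q)$ lies in a box of volume $O(V)$. The next two lemmas concern Cases I--III.

\begin{lemma}
$B_1,B_2,B_3\lsm1$.
\end{lemma}
\begin{proof}
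Divide the $i$-th coordinate by the size of $\Phi_i$ on $Q$. This divides volumes by $V$. The resulting map $\Psi$ has bounded derivatives, and by \eqref{ds} all derivatives of $\ds\Psi$ are $O(\beta)$. Also
\[
|\dt\Psi\times\dt^2\Psi|\sim1,\qquad\det(\dt\Psi,\dt^2\Psi,\ds\Psi)=O(\beta\Theta).
\]
Let $(\tau_0,s_0)$ be the centre of $Q$, let $a\lsm1$, and let $\Omega$ be the part of $Q$ where $|\tau-\tau_0|\le a$. Use the Frenet frame of $\Psi(\cdot,s_0)$ at $\tau_0$. On $\Omega$ the binormal of $\Psi(\cdot,s)$ differs from the third vector of this frame by $O(a+\beta)$. Hence
\[
\dt\Psi(\tau,s_0)=\big(O(1),O(a),O(a^2)\big),\qquad\ds\Psi=\big(O(\beta),O(\beta),O(\beta(\Theta+a+\beta))\big).
\]
Suppose that $b\lsm a$, $\beta\lsm ab$ and $\beta\Theta\lsm a^2b$. Then $b\,\dt\Psi(\tau,s_0)$ and $\ds\Psi$ lie in a bounded dilate of the box with sides $b,ab,a^2b$. So $O(a/b)$ translates of this box cover $\Psi(\Omega)$, and \eqref{cover} gives
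\[
ma\lsm(Va^3b^3)^\alpha(a/b)^\sigma .
\]
In each of Cases I--III we have $\beta\lsm\Theta^2$. We may therefore take $a=b=1$, or $a=b=(\beta\Theta)^{1/3}$, or $a=\Theta$ and $b=\beta/\Theta$. These choices give the three bounds.
\end{proof}

\begin{lemma}
$B_4,B_5\lsm1$.
\end{lemma}
\begin{proof}
This time divide the $i$-th coordinate by the size of $\Lambda/N_i$ on $Q$. This divides volumes by $\Delta$. We keep the notation $\Phi,N,u,v$ for the rescaled objects. Now $\Phi$ has bounded derivatives, $|\dt\Phi|\sim1$, all derivatives of $\ds\Phi$ are $O(\delta)$, and $N_i\sim\delta$. So $O(1/\delta)$ cubes of side $\delta$ cover $\Phi(Q)$, which gives $B_4\lsm1$.

Let $a=\eta^{1/2}$ if $\eta\ne0$, and let $a>0$ be arbitrarily small otherwise. In either case $a\lsm\Theta$. Put $\rho=\delta/\Theta$ and $\n=N/N_2=(u,1,v)$. Since $\dt u\sim1$, we may use $(u,s)$ as coordinates, and derivatives now refer to them. Both $\ds v$ and $\partial_u\ds v$ are $O(a^2)$. Differentiating $\n\cdot\partial_u\Phi=\n\cdot\ds\Phi=0$ gives
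\begin{equation}\label{II}
\partial_u\n\cdot\partial_u\Phi\sim\theta,\qquad\partial_u\n\cdot\ds\Phi=\ds\n\cdot\partial_u\Phi=O(a^2).
\end{equation}
Let $\n_0,\n_1$ be the values of $\n,\partial_u\n$ at the centre $(u_0,s_0)$. These vectors are uniformly independent, so there is a parallelepiped $K$ of volume $\sim\rho^3a^3$ comparable to
\[
\{z:\ |z|\le\rho,\ |\n_1\cdot z|\le\rho a,\ |\n_0\cdot z|\le\rho a^2\}.
\]
For $u-u_0=O(a)$ we have $\n=\n_0+(u-u_0)\n_1+O(a^2)$ and $\partial_u\n=\n_1+O(a)$. Thus a tangent vector $z$ at such a point lies in $CK$ provided that
\begin{equation}\label{tang}
|z|\lsm\rho,\qquad\partial_u\n\cdot z\lsm\rho a .
\end{equation}
By \eqref{II} this holds for $z=b\,\partial_u\Phi$, where $b=\rho a/\Theta$. We claim that it also holds for $z=Z\Phi$, for some vector field $Z=\ds+O(a)\partial_u$.

If $Q$ is regular, choose $Z$ so that $\partial_u\n\cdot z=0$. By \eqref{II} its $\partial_u$-coefficient is $O(a^2/\Theta)=O(a)$. We have $\partial_u\Phi\times z=\partial_u\Phi\times\ds\Phi=O(\delta)$. Taking the cross product with $\partial_u\n$ gives $\Theta|z|\lsm\delta$, which proves \eqref{tang}.

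If $Q$ is not regular, then $\rho\sim\Theta$, and we take $Z=\ds$. The second part of \eqref{tang} follows from \eqref{II}. For the first part, differentiate $u\,\dt\Phi_1+\dt\Phi_2+v\,\dt\Phi_3=0$ in $s$ with $\tau$ fixed. By Lemma \ref{theta}, the $s$-derivative of $u$ with $\tau$ fixed is $O(\Theta)$. Hence $|z|\lsm\Theta$, and the claim is proved.

Let $\Omega=\{|u-u_0|\le ca,\ |s-s_0|\le c\}$ with $c$ small. Following the flow of $Z$, we see that every point of $\Phi(\Omega)$ lies within $CK$ of the arc $\{\Phi(u,s_0):|u-u_0|\le Ca\}$. This arc is covered by $O(a/b)=O(\Theta^2/\delta)$ translates of $K$. So \eqref{cover} gives
\[
ma\lsm(\Delta\rho^3a^3)^\alpha(\Theta^2/\delta)^\sigma .
\]
If $\eta\ne0$, this says that $B_5\lsm1$. If $\eta=0$, letting $a\to0$ gives $\alpha\le1/3$.
\end{proof}

\section{Preliminary estimates}\label{prelim}

We write $h$ for differential entropy and $H$ for discrete entropy. The duality in the first lemma is a case of that of Carlen and Cordero-Erausquin \cite{CC}.

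\begin{lemma}\label{dual}
Let $Tf(x)=\int f(x-\Phi(t))w(t)\,dt$, where $w\ge0$ is a simple function with bounded support. Then
\[
\log\|T\|_{p\to q}=\sup\Big\{h(Y,t)-\frac{h(Y)}p-\frac{h(X)}{q'}+\E\log w(t)\Big\},
\]
where $X=Y+\Phi(t)$, and $(Y,t)$ ranges over random variables in $\R^3\times\{w>0\}$ with bounded, compactly supported densities.
\end{lemma}
\begin{proof}
Let $f,g\ge0$ be bounded and compactly supported, with $\|f\|_p=\|g\|_{q'}=1$. For any such $(Y,t)$, Jensen's inequality gives
\[
\log\langle Tf,g\rangle\ge h(Y,t)+\E\log\big(f(Y)g(X)w(t)\big),
\]
with equality when the density is proportional to $f(Y)g(X)w(t)$. It also gives $\E\log f(Y)\le-h(Y)/p$, with equality when $f^p$ is the density of $Y$, and similarly for $g$. Both inequalities in the lemma follow.
\end{proof}

We need two more consequences of Jensen's inequality. First, let $Z$ be a random vector, and let $F$ be a $C^1$ map with Jacobian $J$ which is at most $C$-to-one where $J\ne0$. Then, for every probability density $g$,
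\begin{equation}\label{cov}
h(Z)+\E\log|J(Z)|\le-\E\log g(F(Z))+\log C .
\end{equation}
Second, if $Z$ is integer-valued, then comparison with the distribution $c_\varepsilon e^{-\varepsilon|k|}$ gives
\begin{equation}\label{gibbs}
H(Z)\le\varepsilon\,\E|Z|+C_\varepsilon\qquad(\varepsilon>0).
\end{equation}

Let $t$ have a bounded density $\varrho$ on a set of finite measure, and let $k=k(t)$ take finitely many integer values. We call the sets on which both $k$ and $i=\lfloor\log\varrho\rfloor$ are constant \emph{cells}. Let $\ell$ be the logarithm of the Lebesgue measure of the cell containing $t$. Given its cell, $t$ has density at most $e^{1-\ell}$. The next lemma plays the role of the logarithmic Hardy--Littlewood--Sobolev inequality \cite{CL}. Primes refer to an independent copy of $t$.

\begin{lemma}\label{cells}
For every $\varepsilon>0$ we have $h(t)\le\E\ell+\varepsilon\,\E(|\ell-\ell'|+|k-k'|)+C_\varepsilon$.
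\end{lemma}
\begin{proof}
The logarithm of the probability of a cell is $i+\ell+O(1)$. So $H(i,k)$ is finite, and
\[
h(t)=\E\ell+H(i,k)+O(1),\qquad\E|i-i'|\le\E|\ell-\ell'|+2H(i,k)+O(1).
\]
Conditioning on $(i',k')$ shows that $H(i,k)\le H(i-i')+H(k-k')$. Apply \eqref{gibbs} with a small $\varepsilon$, and absorb the multiple of $H(i,k)$.
\end{proof}

The following sublevel estimate is of the type proved by Gressman \cite{G11}.

\begin{lemma}\label{wedge}
Let $\gamma>0$, and let $z_1,z_2$ be independent random vectors in $\R^2$. Suppose that $\mathbb P(z_i\in K)\le(|K|/a_i)^\gamma$ for all convex sets $K$. Then
\[
\E\log|z_1\wedge z_2|\ge\tfrac12\log(a_1a_2)-C_\gamma .
\]
\end{lemma}
\begin{proof}
Let $\omega=\mathbb P(|z_1\wedge z_2|\le R)$. With probability at least $\omega/2$, the point $z_2$ is such that the strip $S=\{z:|z\wedge z_2|\le R\}$ satisfies $\mathbb P(z_1\in S)\ge\omega/2$. Fix such a $z_2$, and let $z,z',z''$ be independent copies of $z_1$ conditioned to lie in $S$. With probability at least $1/3$, $|z\wedge z'|$ is the largest of the three products. Then $z''$ lies in the parallelogram $[-1,1]z+[-1,1]z'$, of area $4|z\wedge z'|$. The hypothesis therefore gives $|z\wedge z'|\ge ca_1\omega^{1/\gamma}$ with probability at least $1/6$, for a small $c>0$.

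By Fubini's theorem there are fixed $z,z'$ satisfying this bound for which
\[
\mathbb P(|z\wedge z_2|\le R,\ |z'\wedge z_2|\le R)\ge\omega^3/48 .
\]
This event confines $z_2$ to a parallelogram of area $4R^2/|z\wedge z'|$. Hence $\omega^4\lsm(R^2/a_1a_2)^\gamma$. Integrating this bound in $\log R$ proves the lemma.
\end{proof}

The next proposition uses the inflation map of Oberlin \cite{O00}. It is close to results in \cite{G13} and, for polynomial $\varphi$, in \cite{G22}.

\begin{proposition}\label{gauss}
Let $0<\gamma\le1$, and let $\Omega$ be a measurable set near the origin such that
\[
|\{y\in\Omega:\nabla\varphi(y)\in K\}|\le C_0|K|^\gamma\quad\text{for all convex }K\subseteq\R^2 .
\]
Then $\|\A_\Omega\|_{p\to q}\lsm C_0^{1/(3\gamma+1)}$ for $\frac1p=\frac{2\gamma+1}{3\gamma+1}$ and $\frac1q=\frac1{3\gamma+1}$, that is, for $\alpha=\frac{2\gamma}{3\gamma+1}$ and $\sigma=\frac32\alpha$.
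\end{proposition}
\begin{proof}
Take $(Y,y)$ as in Lemma \ref{dual}. Let $y_0,y_1,y_2$ be conditionally independent copies of $y$ given $Y$, and let $X_i=Y+\Phi(y_i)$. The map $(Y,y_0,y_1,y_2)\mapsto(X_0,X_1,X_2)$ has Jacobian
\[
J=\pm(\nabla\varphi(y_1)-\nabla\varphi(y_0))\wedge(\nabla\varphi(y_2)-\nabla\varphi(y_0)).
\]
By Gabrielov's theorem it has bounded multiplicity where $J\ne0$. Taking for $g$ the product of the densities of the $X_i$, we get from \eqref{cov}
\[
h(Y)+3h(y|Y)+\E\log|J|\le3h(X)+C .
\]
Form the cells of the conditional density of $y$ given $Y$, with $k=0$. Condition on $Y$, on the cells of the three points, and on the point whose cell is smallest. Lemma \ref{wedge} applies to the other two points, with $a_i^\gamma=e^{\ell_i-1}/C_0$. The mean of the two largest of $\ell_0,\ell_1,\ell_2$ has expectation at least $\E\ell_0+\frac14\E|\ell_0-\ell_1|$. By Lemma \ref{cells},
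\[
\gamma\,\E\log|J|\ge h(y|Y)-\log C_0-C .
\]
Substituting $h(y|Y)=h(Y,y)-h(Y)$, we obtain
\[
(3\gamma+1)h(Y,y)\le(2\gamma+1)h(Y)+3\gamma\,h(X)+\log C_0+C .
\]
Now apply Lemma \ref{dual}.
\end{proof}

\section{The line $3\alpha=2\sigma$ and Case 0}\label{edge}

From now on we assume (d) in a fixed chart. The case $\alpha=0$ is trivial, so let $\alpha>0$. By duality we may assume that $\sigma=1-1/q$. Then $1<p\le2$, $q<\infty$ and $\alpha\le1/2$, and $(\alpha,\sigma)$ are affine coordinates for $(1/p,1/q)$. All sums over squares may be taken finite, since our bounds do not depend on the number of terms.

Let $\xi=(\xi_1,\xi_2)$ be the quotients of two of the $N_i$ by the one that divides them. Then $\xi$ is the image of $\nabla\varphi$ under a projective map which is a diffeomorphism near $0$. So $\xi$ may replace $\nabla\varphi$ in Proposition \ref{gauss}. Put $R=D/m^3\sim\xi_1\xi_2$. For every square $Q$ and every convex set $K$,
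\begin{equation}\label{strip}
|\{y\in\pi(Q):\xi(y)\in K\}|\lsm m\min\Big\{\Big(\frac{|K|}R\Big)^{1/3},\ \frac{|K|}{\eta R}\Big\}.
\end{equation}
The second bound holds because $\xi$ has Jacobian $\sim\eta R$ in $(\tau,s)$ and bounded multiplicity. If $\eta\sim1$, it implies the first. If $\eta\not\sim1$, then $\xi_i=c_ie^{\kappa_i\tau}(1+o(1))$ with distinct nonzero $\kappa_1,\kappa_2$, by \eqref{rank1} and (ii). After rescaling $\xi_1,\xi_2$ to unit size, the curves $s=\mathrm{const}$ have curvature $\sim1$. Three $\rho$-separated points on such a curve span a triangle of area $\gtrsim\rho^3$, which gives the first bound.

\begin{lemma}\label{edgesum}
Let $\Omega$ be the union of the sets $\pi(Q)$ over a family of squares on which
\begin{equation}\label{edgehyp}
mD^{-\alpha/2}\eta^{(1-3\alpha)/2}\lsm1 .
\end{equation}
Suppose either that $\eta\sim1$, or that $\alpha>1/3$, $\eta\ne0$, $\eta\not\equiv1$ and all the squares have the same index $j$. Then $\A_\Omega$ is uniformly bounded at $(\alpha,\sigma)$ for every $\sigma\ge3\alpha/2$.
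\end{lemma}
\begin{proof}
By duality and interpolation we may take $\sigma=3\alpha/2$. With $\gamma=\alpha/(2-3\alpha)$, condition \eqref{edgehyp} reads $m\lsm R^\gamma\eta^{(3\gamma-1)/2}$. We verify the hypothesis of Proposition \ref{gauss}.

If $\eta\sim1$, the image of $\mathbf 1_\Omega\,dy$ under $\xi$ has density $O(|\xi_1\xi_2|^{\gamma-1})$. Let $K$ have horizontal width $a$ and longest vertical chord $b$. The integral of this density over $K$ is $O(a^\gamma b^\gamma)$, and $ab\le2|K|$.

In the other case $R\equiv1$, and $\eta$ is comparable to a nonconstant geometric sequence in $k$. If $1/3<\gamma<1$ and $\kappa=|K|/R$, then \eqref{strip} gives the bound
\[
R^\gamma\sum_k\eta_k^{(3\gamma-1)/2}\min\{\kappa^{1/3},\kappa/\eta_k\}\lsm R^\gamma\kappa^\gamma=|K|^\gamma .
\]
If $\gamma=1$, then \eqref{edgehyp} says that $\det\varphi''\gtrsim1$ on $\Omega$, and bounded multiplicity suffices.
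\end{proof}

In Case 0, \eqref{case0} shows that \eqref{edgehyp} is the condition $B_1\lsm1$. So Lemma \ref{edgesum} settles this case.

\section{Cases I, II and III}\label{parallel}

Let $T_Qf(x)=\int_Qf(x-\Phi)\,d\tau ds$ and $T_{jk}=T_{Q_{jk}}$. We must bound $\sum_{j,k}m_{jk}T_{jk}$. We use the following points $(\alpha,\sigma)$:
\begin{gather*}
O=(0,0),\qquad O'=(0,\tfrac12),\qquad P_1=(\tfrac16,\tfrac12),\qquad P_1'=(\tfrac16,\tfrac7{12}),\\
P_2=(\tfrac13,\tfrac23),\qquad P_3=(\tfrac13,\tfrac12),\qquad P_4=(\tfrac12,\tfrac34).
\end{gather*}
The points $P_1,\dots,P_4$ correspond to $(p,q)=(\frac32,2),(\frac32,3),(\frac65,2),(\frac43,4)$.

\subsection{Orthogonality at $P_2$}
Write $c_Q$ for the value of $\Lambda\Theta$ at the centre of $Q$.

\begin{lemma}\label{sublevel}
Let $Q,Q'$ be regular squares, possibly equal, with the same index $j$ and with $c_Q\ge c_{Q'}$. For $t=(\tau,s)\in Q$ and $t'=(\tau',s')\in Q'$, put $J=N(t)\cdot\dt\Phi(t')$. If either of $t,t'$ is fixed, then for every $\kappa>0$ the set of values of the other for which $|J|\le\kappa c_Q$ has measure $O(\kappa)$.
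\end{lemma}
\begin{proof}
Quantities such as $\Lambda,\Theta,\delta$ refer to $Q$, and primed ones to $Q'$. Below, $o(1)$ is small with $r$ and $r_0$. If $A_i$ is a multiple of $A_1$, then $\Phi_i(t')=\Phi_i(t)(1+o(1))$. In Case I we have $c_Q\sim V$, so $\Phi_3(t')\lsm\Phi_3(t)$. Thus, whenever $\nu_3=0$, the third term of $J$ and its derivatives are $o(\Lambda)$. Let $l$ be the $\tau$-derivative of the logarithm of the monomial part of $N_1\Phi_1$. For $a=1,2$ we obtain
\begin{align*}
\partial_{\tau'}^aJ&=N_1\Phi_1(t)\Big(\sum\nu_i\lambda_i^{a+1}+o(1)\Big),\\
\dt^aJ&=N_1\Phi_1(t)\Big(\sum\nu_i(l-\lambda_i)^a\lambda_i+o(1)\Big).
\end{align*}
Recall that $\sum\nu_i\lambda_i=0$. In Cases I and II we have $\sum\nu_i\lambda_i^2\ne0$. Both first derivatives are then $\sim\Lambda\sim c_Q$, and the lemma follows.

In Case III we have $\sum\nu_i\lambda_i^2=0$. The $\lambda_i$ are distinct and positive, so $\sum\nu_i\lambda_i^3\ne0$, and both second derivatives are $\sim\Lambda$. Since $\Lambda\equiv\delta$, we have $\delta'\Theta'\lsm\delta\Theta$. Regularity of both squares then gives $\delta+\delta'\lsm\Theta^2/M$. Now take $\tau=\tau'$, and integrate \eqref{ds} and its $\tau$-derivatives from $s$ to $s'$. As $\delta$ is comparable to a nonconstant exponential in $s$, we get
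\[
J=O(\Lambda\Theta^2/M),\qquad\partial_{\tau'}J,\ -\dt J=N\cdot\dt^2\Phi(t)+O(\Lambda\Theta^2/M)\sim\Lambda\Theta .
\]
Let $F$ be $\pm J/\Lambda$, as a function of $\tau$ or of $\tau'$ alone, with the sign chosen so that $F''>0$. Extend $F$ to $\R$ with $F''\sim1$. Then $F-\min F\sim(F')^2$. For large $M$, evaluation at $\tau=\tau'$ shows that $\min F$ is negative and $\sim\Theta^2$. Hence $F'\sim\Theta$ wherever $|F|\le c\Theta^2$, with $c$ small. This proves the lemma for $\kappa\le c\Theta$. For $\kappa>c\Theta$, the second derivative gives the bound $O((\kappa\Theta)^{1/2})=O(\kappa)$.
\end{proof}

\begin{proposition}\label{orth}
Let $Q_k$ be a family of regular squares with the same index $j$. Suppose that it consists of one square, or that $c_k=c_{Q_k}$ is comparable to a geometric sequence in $k$ with a fixed ratio different from $1$. Let $P=(1-w)P'+wP_2$, where $0<w\le1$ and $P'$ corresponds to some exponents $p\le q$. Then, for all $m_k>0$,
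\[
\Big\|\sum_km_kT_{Q_k}\Big\|_P\lsm\sup_k\ m_k\|T_{Q_k}\|_{P'}^{1-w}c_k^{-w/3}.
\]
\end{proposition}
\begin{proof}
Splitting by the parity of $k$, we may assume that the squares are essentially disjoint. Take $(Y,t)$ as in Lemma \ref{dual}, let $k$ be the index of the square containing $t$, and put
\[
\mathcal E(P)=h(Y,t|k)-\frac{h(Y|k)}p-\frac{h(X|k)}{q'} .
\]
This is an affine function of $P$. By Lemma \ref{dual}, $\mathcal E(P')\le\E\log\|T_{Q_k}\|_{P'}$. Moreover,
\[
h(Y,t)-\frac{h(Y)}p-\frac{h(X)}{q'}=\mathcal E(P)-\alpha H(k)+\frac{H(k|Y)}p+\frac{H(k|X)}{q'} .
\]
It therefore suffices to show that, for every constant $C_1$,
\begin{equation}\label{gain}
3\mathcal E(P_2)\le-\E\log c_k-C_1H(k|Y)+C,
\end{equation}
together with the same inequality for $H(k|X)$. The latter follows on replacing $\Phi$ by $-\Phi$.

Let $t_0,t_1$ be conditionally independent copies of $t$ given $Y$, with indices $k_0,k_1$, and let $X_i=Y+\Phi(t_i)$. Condition on $(k_0,k_1)$. If $c_{k_0}\ge c_{k_1}$, use the map $(Y,t_0,t_1)\mapsto(X_0,X_1,s_1)$, whose Jacobian is $J=\pm N(t_0)\cdot\dt\Phi(t_1)$. Otherwise exchange the roles of $0$ and $1$. The multiplicity is bounded by Gabrielov's theorem, because fixing $s_1$ is a linear equation in the chart variables, whose coefficients may be taken from a compact set.

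In \eqref{cov}, let $g$ be the product of the density of $X$ given $k=k_0$, the density of $X$ given $k=k_1$, and the uniform density on the range of the last variable. Averaging over $(k_0,k_1)$ gives
\[
h(Y,t_0,t_1|k_0,k_1)+\E\log|J|\le2h(X|k)+C .
\]
Since $H(k_0,k_1)\le H(k)+H(k_0-k_1)$, the first term is at least
\[
h(Y,t|k)+h(t|Y)-H(k_0-k_1).
\]
Form the cells of the conditional density of $t$ given $Y$, with the label $k$. Given $Y$ and the cells of $t_0,t_1$, Lemma \ref{sublevel} shows that
\[
\mathbb P\big(|J|\le\kappa\max\{c_{k_0},c_{k_1}\}\big)\lsm\kappa\,e^{-\max\{\ell_0,\ell_1\}} .
\]
Use $\max\{x,y\}=\frac12(x+y)+\frac12|x-y|$ and then Lemma \ref{cells}. For some $c>0$ we obtain
\begin{align*}
\E\log|J|&\ge\E\log c_k+\E\ell_0+\tfrac12\E|\ell_0-\ell_1|+2c\,\E|k_0-k_1|-C\\
&\ge\E\log c_k+h(t|Y)+c\,\E|k_0-k_1|-C .
\end{align*}
Finally, $h(t|Y)\ge h(t|Y,k)=h(Y,t|k)-h(Y|k)$. Combining these inequalities,
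\[
3\mathcal E(P_2)\le-\E\log c_k-c\,\E|k_0-k_1|+H(k_0-k_1)+C .
\]
As $H(k|Y)=H(k_1|Y,k_0)\le H(k_0-k_1)$, \eqref{gain} now follows from \eqref{gibbs}.
\end{proof}

\subsection{A single square}
\begin{lemma}\label{single}
We have
\[
\|T_Q\|_{P_2}\lsm(\Lambda\Theta)^{-1/3},\qquad\|T_Q\|_{P_3}\lsm D^{-1/6},\qquad\|T_Q\|_{P_4}\lsm W^{-1/4}.
\]
In Cases II and III we also have $\|T_Q\|_{P_1},\|T_Q\|_{P_1'}\lsm V^{-1/6}$.
\end{lemma}
\begin{proof}
The bounds at $P_3$ and $P_4$ follow from \eqref{strip} and Proposition \ref{gauss}, with $\gamma=1/3$ and $\gamma=1$. The bound at $P_2$ is contained in Proposition \ref{orth} if $Q$ is regular. Otherwise $\Lambda\Theta\sim D^{1/2}$, and we interpolate between $P_3$ and its dual.

For $P_1$ we recall Oberlin's argument \cite{O87}. Rescale the $\Phi_i$ to unit size and fix $s$. Since the $\lambda_i$ are distinct and positive, we obtain a curve $(x,g(x))$ with $\det(g'',g''')\sim1$. Let $T$ be convolution with this curve. Then $T^*T$ is convolution with the image of $dx\,da$ under $(a,g(x+a)-g(x))$. The plane curves $x\mapsto(g(x+a)-g(x))/a$ have speed and curvature $\sim1$. By \cite{L} and scaling, the slice with first coordinate $a$ maps $L^{3/2}(\R^2)$ to $L^3(\R^2)$ with norm $O(|a|^{-2/3})$. Fractional integration in the first variable shows that $T^*T$ maps $L^{3/2}$ to $L^3$, so $T$ maps $L^{3/2}$ to $L^2$. Now integrate in $s$ and undo the rescaling. The bound at $P_1'$ follows by duality and interpolation.
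\end{proof}

At $O$ and $O'$ the norm of $T_Q$ is $O(1)$. Our point $P=(\alpha,\sigma)$ lies in the triangle $OO'P_4$. Each row of the following table divides this triangle into convex polygons.
\[
\begin{array}{c|ccccc}
&B_1&B_2&B_3&B_4&B_5\\\hline
\mathrm{I}&OO'P_2&&&OP_2P_3&P_2P_3P_4\\
\mathrm{II}&OO'P_1'P_1&P_1P_1'P_2&OP_1P_2&OP_2P_3&P_2P_3P_4\\
\mathrm{III}&OO'P_1'P_1&P_1P_1'P_2&P_1P_2P_3&OP_1P_3&P_2P_3P_4
\end{array}
\]
At each vertex of a polygon in column $i$, the quantity $B_i/m$ is comparable to the bound for $T_Q$ just obtained. This is checked by substitution, using $\Lambda=\beta V=\delta\Delta$, $D=\Delta^2\delta^3$, $W=\eta D$ and the relations listed under Cases I--III.

Write $P$ as a convex combination of the vertices of a polygon containing it. If $\eta=0$, then $\alpha\le1/3$, and we avoid the last column. Let $w_1$ be the total weight of $P_1$ and $P_1'$, and let $w_2,w_3,w_4$ be the weights of $P_2,P_3,P_4$. Since $\log B_i$ is affine in $P$, interpolation and (d) give
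\begin{equation}\label{U}
\|mT_Q\|_P\lsm B:=mV^{-w_1/6}(\Lambda\Theta)^{-w_2/3}D^{-w_3/6}W^{-w_4/4}\sim B_i\lsm1 .
\end{equation}
Note that $V\equiv1$ whenever $w_1>0$.

\subsection{Summation in $k$}
\begin{lemma}\label{sumk}
$\sup_j\|\sum_km_{jk}T_{jk}\|_P\lsm1$.
\end{lemma}
\begin{proof}
By Lemma \ref{theta}, the squares fall into at most three classes: regular squares with $\Theta\equiv1$, regular squares with $\Theta^2\sim\eta$ in Case III, and irregular squares, on which $\Theta^2\sim\delta$. We treat one class at a time. On it, $B$ and $\Lambda\Theta$ are comparable to exponentials of linear functions of $(j,k)$. If $B\not\equiv1$, we sum a geometric series in \eqref{U}. So assume that $B\equiv1$.

\medskip
\noindent\textit{Regular squares, $w_2>0$.} We claim that $\Lambda\Theta\not\equiv1$. If $\Theta\equiv1$, this is \eqref{nonconst}. Otherwise we are in Case III with $\Theta^2\sim\eta$, and \eqref{rank1} gives $W\equiv\delta(\Lambda\Theta)^2$. If $\Lambda\Theta\equiv1$, then $B\equiv\delta^{1-w_3/2-w_4/4}\not\equiv1$, a contradiction. So Proposition \ref{orth} applies with $w=w_2$, and it bounds the sum by $\sup B\lsm1$.

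\medskip
\noindent\textit{Regular squares, $w_2=0$ and $\eta\sim1$.} We are in Case I or II. If $P$ were in the polygon $OO'P_1'P_1$ of Case II, we would have $B\equiv m\not\equiv1$. So $P$ lies on the segment $OP_4$. There the condition $B_4\lsm1$ is \eqref{edgehyp}, and Lemma \ref{edgesum} applies.

\medskip
\noindent\textit{The remaining possibilities.} Here $\eta\not\sim1$, and either $w_2=0$ or $\Theta^2\sim\delta$. By \eqref{rank1},
\[
B\equiv\delta^{1-w_2/2-w_3/2-3w_4/4}\,\eta^{-w_4/4},
\]
and the exponent of $\delta$ is positive. Since $B\equiv1$, we must have $w_4>0$ and $\eta\not\equiv1$. In particular $\alpha>1/3$. Now
\[
B_5=mD^{-\alpha/2}\eta^{(1-3\alpha)/2}(\delta/\Theta^2)^{\sigma-3\alpha/2}.
\]
The last factor is $\sim1$, because either $P$ lies on $P_3P_4$ or $\Theta^2\sim\delta$. So \eqref{edgehyp} holds, and Lemma \ref{edgesum} applies again.
\end{proof}

\subsection{Summation in $j$}\label{sumj}
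Replace the indicator functions of the squares by translates of a smooth bump function, so that the translates have sum $\sim1$. Let $T_j$ be the resulting version of $\sum_km_{jk}T_{jk}$. It is convolution with a positive measure $\mu_j$, and $\|T_j\|_P\lsm1$. Let $T$ be a finite sum of the $T_j$.

Put $d=2$ in Case I, and $d=3$ in Cases II and III. Let $\Gamma_j$ be the $d\times d$ diagonal matrix with entries $e^{\lambda_ijr_0}$, $i\le d$. Choose a smooth partition of unity
\[
1=\zeta_0+\sum_{a<b\le d}\zeta_{ab}
\]
on $\R^d$ by symbols of order zero, with the following supports. The function $\zeta_0$ is supported in the union of a ball and a narrow conic neighbourhood of the coordinate axes. The function $\zeta_{ab}$ is supported where $\xi_a\sim\xi_b\sim|\xi|\gtrsim1$. Let $S_j^0$ and $S_j^{ab}$ have multipliers $\zeta_0(\Gamma_j\xi)$ and $\zeta_{ab}(\Gamma_j\xi)$, acting in the first $d$ variables.

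We first bound $\sum_jS_j^0T_j$. Consider the function
\[
\mathcal K(x)=\sum_{j\in\mathbb Z}(\det\Gamma_j)^{\alpha-1}(1+|\Gamma_j^{-1}x|)^{-L},\qquad x\in\R^d,
\]
with $L$ large. It lies in $L^{1/(1-\alpha),\infty}(\R^d)$, by its homogeneity under the $\Gamma_j$. So convolution with $\mathcal K$ maps $L^p(\R^d)$ to $L^q(\R^d)$.

Let $d=3$. The measure $\mu_j$ is supported in a box of volume $O(\det\Gamma_j)$. Testing $T_j$ on this box shows that its mass is $O((\det\Gamma_j)^\alpha)$. After rescaling by $\Gamma_j$, the measure is a superposition of smooth measures on the curves $s=\mathrm{const}$, and each component of the velocity of these curves is $\sim1$. By integration by parts, the product of their Fourier transforms with $\zeta_0$ is uniformly Schwartz. Hence the kernel of $\sum_jS_j^0T_j$ is $O(\mathcal K)$.

Let $d=2$. Since $\ds\Phi_3\sim\Phi_3$, we may use $\tau$ and $x_3=\Phi_3$ as coordinates on each square. For given $j$ and $x_3$, boundedly many $k$ occur. As $B_1\lsm1$, the slice of $\mu_j$ at height $x_3$ has mass $O((\det\Gamma_j)^\alpha|x_3|^{\alpha-1})$. It is a sum of smooth measures on plane curves. After rescaling, both components of their velocities are $\sim1$, because $\ds\Phi_2=o(\Phi_2)$. As before, the kernel of $\sum_jS_j^0T_j$ is $O(\mathcal K(x_1,x_2)|x_3|^{\alpha-1})$. In both cases we conclude that $\|\sum_jS_j^0T_j\|_P\lsm1$.

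Now fix $a<b$ and write $S_j=S_j^{ab}$. Define $\tilde S_j$ by a similar symbol with slightly larger support, so that $S_j\tilde S_j=S_j$. Since $\lambda_a\ne\lambda_b$, the supports of these multipliers have bounded overlap in $j$. By the Marcinkiewicz multiplier theorem, $\sum\pm S_j$ and $\sum\pm\tilde S_j$ are bounded on $L^p$ and $L^{q'}$, uniformly in the signs. Hence
\[
\Big\|\sum_jS_jT_jf\Big\|_q\lsm\Big\|\Big(\sum_j|T_j\tilde S_jf|^2\Big)^{1/2}\Big\|_q,\qquad\Big\|\Big(\sum_j|\tilde S_jf|^2\Big)^{1/2}\Big\|_p\lsm\|f\|_p .
\]
The map $(f_j)\mapsto(T_jf_j)$ has norm $O(1)$ from $L^p(\ell^p)$ to $L^q(\ell^p)$, by Minkowski's inequality. It has norm at most $\|T\|_P$ from $L^p(\ell^\infty)$ to $L^q(\ell^\infty)$, by positivity. Since $p\le2$, we may interpolate to $\ell^2$. Altogether,
\[
\|T\|_P\lsm1+\|T\|_P^{1-p/2}.
\]
As $\|T\|_P$ is finite, it is $O(1)$. This proves (d)$\Rightarrow$(a).

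\section{Cylinders}\label{cyl}

If $\varphi=0$, then arbitrarily thin boxes in \eqref{cover} force $\alpha=0$, where boundedness is trivial. Otherwise, after a linear change of variables, $\varphi=y_2^kg(y_2)$ with $k\ge2$ and $g(0)\ne0$. Boxes with sides $1,\rho,\rho$ and $1,\rho,\rho^k$ show that (c) implies
\[
2\alpha\le\sigma,\qquad(k+1)\alpha\le1 .
\]
Conversely, under these conditions convolution with the plane curve $(y_2,\varphi)$ maps $L^p(\R^2)$ to $L^q(\R^2)$, as is well known \cite{C88,BOS}. Indeed, its dyadic pieces are uniformly bounded by \cite{L} and scaling, and they are summed exactly as in Section \ref{sumj}. Young's inequality in $x_1$ then gives (a).

\section{Resolution of singularities and a relation between $\theta$ and the Hessian determinant}\label{last}

\begin{proof}[Proof of Proposition \ref{charts}]
We use embedded resolution of singularities on a smooth real-analytic surface. After finitely many blow-ups of points, a given finite set of nonzero germs and the Jacobian of the blow-down map become near-monomials, in common local coordinates, at every point of the compact fibre.

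Let $\mathcal W$ be a finite-dimensional space of germs at a point. Resolve a basis of $\mathcal W$ and the differences of its elements. At each point of the fibre the exponents of the basis are then totally ordered \cite[Lemma 4.7]{BM}, so some $f_0\in\mathcal W$ divides all of $\mathcal W$. Those $f\in\mathcal W$ for which $f/f_0$ vanishes at this point form a hyperplane $\mathcal W'$. Every element of $\mathcal W\setminus\mathcal W'$ is a unit times $f_0$. These properties persist at all points above the given one under further blow-ups. Repeating the step with $\mathcal W'$, and so on, we obtain a complete flag in $\mathcal W$.

Do this for the span of the components of $\Phi$, and then for the span of the components of $(-\nabla\varphi,1)$. Both spaces are three-dimensional, as the graph is not a cylinder. Finally resolve all the functions $f_0$ that were used, together with $\det\varphi''$ if it is not zero. At each resulting point we have a flag of linear forms on $\R^3$ and a flag of vectors in $\R^3$. Any two complete flags in a vector space have a common adapted basis. In the corresponding linear coordinates, (i) and (ii) hold.

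The identity $N\cdot(t_1\partial_1+t_2\partial_2)\Phi=0$ says that three near-monomials, with the exponents of the $N_i\Phi_i$, have sum zero. A minimal exponent among the three must occur twice, and the corresponding monomial then divides the third term. Number the coordinates accordingly, and multiply one $t_k$ by a positive unit so that $\Phi_1$ becomes a constant multiple of $t^{A_1}$. This gives (iii).

Each of the four quadrants at the point now gives a chart, since the blow-down map is injective where its Jacobian does not vanish. The maps at each stage are proper, so a finite cover exists by compactness.
\end{proof}

\begin{proof}[Proof of Lemma \ref{theta}]
Replace $\delta$ and $\eta$ by their monomial parts. In this proof $O(\delta)$ denotes $\delta$ times a convergent power series, and similarly for $O(\eta)$. By \eqref{ds} and $\beta\sim\delta$, we have $\ds\log|\mathcal L\Phi_i|=O(\delta)$ for $i=2,3$. The definition of $\theta$ therefore gives
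\begin{equation}\label{thetas}
\ds\theta=(\theta-1)\,\ds\log|v|+O(\delta),
\end{equation}
and $\theta-1$ is a unit. Again by \eqref{ds},
\[
N\cdot\ds^2\Phi=-\ds N\cdot\ds\Phi=\frac{N_2N_3}{\Phi_1}\,\ds\log|v|,\qquad N\cdot\dt\ds\Phi=\Lambda\,O(\delta).
\]
Here $N_2N_3/\Phi_1$ is a unit times $\Lambda\delta$. Insert these formulas in the second expression in \eqref{W}, divide by $\Lambda^2\delta$, and use \eqref{thetas}. We obtain
\begin{equation}\label{key}
\ds(\theta^2)=(\text{unit})\cdot\eta+O(\delta).
\end{equation}
Consequently every monomial of $\theta^2$ whose exponent is not a multiple of $A_1$ is divisible by $\eta$ or by $\delta$. The other monomials of $\theta^2$ have totally ordered exponents, so their sum is zero or a unit times a monomial $G\equiv1$. Thus
\[
\theta^2=(\text{unit})\cdot G+O(\eta)+O(\delta).
\]
Put $\Theta_0^2=G+\eta+\delta$. The last identity also holds for complex $t$, so $\theta\lsm\Theta_0$ on a fixed complex neighbourhood of each point $(\tau,s)$. Hence $\ds\theta\lsm\Theta_0$ by Cauchy's estimate, and $\ds\log|v|\lsm\Theta_0$ by \eqref{thetas}.

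Suppose that $\Theta_0^2/\delta$ is large. If $G$ is much larger than $\eta+\delta$, then $\theta^2\sim G\sim\Theta_0^2$. If not, then $\eta\sim\Theta_0^2$, and \eqref{key} gives $\theta\,\ds\theta\sim\Theta_0^2$. Since $\ds\theta\lsm\Theta_0$, we again have $\theta\sim\Theta_0$. It follows that $\Theta\sim|\theta|+\delta^{1/2}+\eta^{1/2}\sim\Theta_0$ everywhere, which completes the proof.
\end{proof}

\end{document}
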